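\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\vn}{\mathcal{L}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Schur}{\mathrm{AP}^{\mathrm{Schur}}_{p,cb}}

\title[Prescribed ranges of approximation]{Noncommutative $L^p$ spaces with prescribed ranges of approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I\subset J$ be any two intervals in $(1,\infty)$ that contain $2$ and are invariant under $p\mapsto p'$. We construct a finitely generated group whose noncommutative $L^p$ space has the completely contractive approximation property for $p\in I$, has the metric approximation property but not the operator space approximation property for $p\in J\setminus I$, and fails Grothendieck's approximation property for $p\notin J$. In particular, this determines all possible ranges of the Schur approximation property of Lafforgue and de la Salle. The groups act on CAT(0) square complexes, and the positive results rest on an $L^p$ Haagerup inequality for such actions.
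\end{abstract}

\maketitle

\section{Introduction}

\subsection{The group construction}\label{construct}

For $j\geq1$, let $K_j,K_j'$ be finite fields of characteristic $2$ with at least $32$ elements. Let $U=\FF_2^5$, and define the additive groups
$$
B_j=U\times K_j^2,\qquad A_j=B_j\times (K_j')^2,\qquad M_j=|B_j|,\quad N_j=|A_j|.
$$
We regard $B_j$ as a subgroup of $A_j$, and assume that
\begin{equation}\label{growth}
M_{j+1}\sim M_j,\qquad N_{j+1}\sim N_j,\qquad N_j\lesssim 2^j .
\end{equation}
Choose additive surjections $\ell:K_j\to U$ and $\ell':K_j'\to U$, and define $\pi:A_j\to U$ by
$$
\pi(u,k_1,k_2,k_1',k_2')=u+\ell(k_1k_2)+\ell'(k_1'k_2').
$$

Let $V_j$ be disjoint finite sets. A \emph{slot} of level $j$ is a pair $\sigma=(v,\{(c+b,c'+b):b\in B_j\})$ with $v\in V_j$ and $c,c'\in A_j$. We abbreviate it as $(v,c,c')$. Let $\Sigma_j^-$ be the set of such slots with $\pi(c+c')=0$, and let $\Sigma_j^+$ consist of the others. We take $|V_j|$ to be minimal subject to $|\Sigma_j^-|\geq 31^j$, so that
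\begin{equation}\label{sizes}
|\Sigma_j^-|=31^j+O(N_j^2),\qquad |\Sigma_j^+|=31\,|\Sigma_j^-|.
\end{equation}

Form a graph with vertices $y_1,y_2$ and all $v\in\bigcup_j V_j$. For $i=1,2$, join $v\in V_j$ to $y_i$ by one edge for each coset in $A_j/B_j$. A slot $\sigma=(v,c,c')$ determines a path from $y_1$ to $y_2$ through $v$, along the edges labelled $c+B_j$ and $c'+B_j$. A \emph{matching} is a collection of disjoint pairs $(\sigma,\sigma')\in\bigcup_j\Sigma_j^+\times\Sigma_{j+1}^-$. Given a matching, we attach one square for each pair, bounded by the paths of $\sigma$ and $\sigma'$. Fix a matching that is maximal subject to the condition that the links of $y_1$ and $y_2$ have no cycles of length at most $4$, and call the resulting square complex $Y$.

For $v\in V_j$, let $\Lambda_v$ be the bipartite graph on two copies of $A_j$ in which $c$ is joined to $c'$ when the slot $(v,c,c')$ is matched. The group $B_j$ acts freely on $\Lambda_v$, and the quotient is the link of $v$ in $Y$. This defines a complex of groups over $Y$, with local group $B_j$ at $v\in V_j$ and trivial local groups elsewhere, whose local development at $v$ has link $\Lambda_v$. (Explicitly, fix representatives of the cosets and of the slots. The two twisting elements at the corner $(v,c,c')$ are the differences between $c,c'$ and their coset representatives. There is no cocycle condition in dimension two.)

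All links in the local developments have girth at least $4$. By \cite[Theorem III.$\mathcal{C}$.4.17]{BH}, a nonpositively curved complex of groups with finitely many shapes of cells is developable, and its simply connected development is CAT(0). We obtain a countable group $\Gamma$ acting on a CAT(0) square complex $X$ with quotient $Y$. The action is free on the lifts of $y_1$ and $y_2$. A lift of $v\in V_j$ has link $\Lambda_v$ and stabilizer $B_j$, acting as above.

\subsection{Approximation properties}

For a discrete group $G$, let $\vn G$ be the von Neumann algebra of the left regular representation $\lambda$, with its canonical trace $\tau$. Let $L^p(\vn G)$ be its completion in the norm $\tau(|f|^p)^{1/p}$. Throughout, $1<p<\infty$ and
$$
\theta=\theta(p)=\Big|\frac12-\frac1p\Big|.
$$
The completely bounded norm of a map $T$ on $L^p(\vn G)$ is the supremum over $r$ of the norms of $\mathrm{id}\otimes T$ on $L^p(\mathbb{M}_r\otimes\vn G,\Tr\otimes\tau)$; see \cite{PX}. For $a:G\to\CC$, the Fourier multiplier $T_a$ is given by $T_a\lambda(g)=a(g)\lambda(g)$.

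A Banach space has the \emph{approximation property} (AP) if the identity is a limit of finite rank maps, uniformly on compact sets. If the maps can be taken to be contractions, it has the \emph{metric} AP (MAP). For $L^p(\vn G)$, requiring complete contractions gives the \emph{completely contractive} AP (CCAP). The CCAP implies the completely bounded AP (CBAP), which implies the operator space AP (OAP), which in turn implies the AP.

Following Lafforgue and de la Salle \cite{LS}, we say that $G$ has $\Schur$ if there is a net of finitely supported functions $a$, converging pointwise to $1$, for which the kernels $a(g^{-1}h)$ are uniformly completely bounded Schur multipliers on the Schatten class $S^p(\ell^2G)$. The only fact about the OAP that we need is \cite[Corollary 3.13]{LS}: if $L^p(\vn G)$ has the OAP, then $G$ has $\Schur$.

\subsection{Main result}

\begin{definition}
A \emph{symmetric interval} is an interval in $(1,\infty)$ that contains $2$ and is invariant under $p\mapsto p'$. It may be open, closed, or equal to $\{2\}$.
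\end{definition}

By duality and interpolation, the set of $p$ for which a given group has $\Schur$ is a symmetric interval. We address the problem of which intervals occur, for this property and for the approximation properties of $L^p(\vn G)$ itself. All of them do, and the Banach space range can be prescribed separately.

\begin{theorem}\label{thm-main}
Let $I\subset J$ be symmetric intervals. There is a finitely generated group $G$ such that:

(i) for $p\in I$, $L^p(\vn G)$ has the CCAP, and hence $G$ has $\Schur$;

(ii) for $p\notin I$, $G$ fails $\Schur$, and hence $L^p(\vn G)$ fails the OAP;

(iii) $L^p(\vn G)$ has the MAP for $p\in J$, and fails the AP for $p\notin J$.
\end{theorem}

This will follow from an exact criterion for the groups constructed above.

\begin{theorem}\label{thm-series}
Let $\Gamma$ be as in Section \ref{construct}. The following statements hold for $G=\Gamma$, and also for a finitely generated subgroup $G\subset\Gamma$ independent of $p$.

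(i) If $\sum_jN_j^{-\theta}=\infty$, then $L^p(\vn G)$ has the CCAP, implemented by finitely supported Fourier multipliers. Otherwise $G$ fails $\Schur$.

(ii) If $\sum_jM_j^{-\theta}=\infty$, then $L^p(\vn G)$ has the MAP. Otherwise it fails the AP.
\end{theorem}

\subsection{A corollary}

\begin{corollary}
(i) There is a finitely generated group $G$ such that, for every $p\neq2$, the space $L^p(\vn G)$ has the MAP and fails the OAP.

(ii) There are finitely generated groups $G_q$, $2\leq q<\infty$, such that for $q<p$ the Banach space $L^p(\vn G_q)$ is not isomorphic to a complemented subspace of $L^p(\vn G_p)$. In particular, there is no trace-preserving embedding of $\vn G_q$ into $\vn G_p$.
\end{corollary}

For (i), take $I=\{2\}$ and $J=(1,\infty)$. For (ii), take $I=J=[q',q]$. The AP passes to complemented subspaces, and the $L^p$ space of a subalgebra is complemented by the conditional expectation.

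\subsection{Literature overview}

Junge and Ruan \cite{JR} proved that if $G$ has the approximation property of Haagerup and Kraus, then $L^p(\vn G)$ has the OAP for all $1<p<\infty$. They also showed that the OAP and the CCAP coincide for these spaces when $\vn G$ is QWEP. Lafforgue and de la Salle \cite{LS} proved that the OAP fails for $SL_3(\ZZ)$ when $p\notin[4/3,4]$, and found a group for which it fails for every $p\neq 2$. De Laat and de la Salle \cite{dLS} showed that the CBAP fails at any given $p\neq2$ for $SL_n(\ZZ)$ with $n$ large. On the Banach space side, it was shown recently that the reduced $C^*$-algebra of $SL_3(\ZZ)$ fails the AP \cite{SL3}.

Positive results beyond the Haagerup--Kraus class have been harder to obtain. De la Salle \cite{dlS} proved that the OAP of $L^p(\vn SL_{2d-1}(\ZZ))$ for a single $p\neq2$ would imply a form of the Kakeya conjecture in dimension $d$. Lai and Liu \cite{LL} proved that lattices in $SL_3$ have $\Schur$ exactly for $4/3\leq p\leq4$. To our knowledge, $\{2\}$, $[4/3,4]$ and $(1,\infty)$ are the only ranges that have been identified in the literature. Our groups are built for the purpose, and we obtain nothing new about lattices. The properties considered here also differ from the $p$-approximation property of An, Lee and Ruan \cite{ALR}, which concerns operators on $\ell^p(G)$ and is strongest at $p=2$.

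Our negative results use the method of telescoping traces of Enflo \cite{Enflo} and Szankowski \cite{Sz}. The individual steps are estimated by character sums, as in the non-Archimedean part of \cite{LS}. The positive results use an inequality descended from Haagerup's \cite{Ha}. Operator-valued versions of his inequality are due to Buchholz \cite{Bu} and Ricard and Xu \cite{RX}, and $L^p$ versions for free products to Junge, Parcet and Xu \cite{JPX}. For operator norm estimates on cube complexes, see Chatterji and Ruane \cite{CR} and Oliveira Santos \cite{OS}. We need a two-sided $L^p$ estimate for complexes that are not locally finite and have stabilizers of unbounded order. Cutoffs that vary slowly over many scales also appear in \cite{LL}.

\subsection{Outline of proof}

Each slot determines an element of $\Gamma$, and matched slots determine the same element. Hence a multiplier has almost the same averages over $\Sigma_j^+$ and $\Sigma_{j+1}^-$. Since $\pi$ is quadratic, the averages over $\Sigma_j^-$ and $\Sigma_j^+$ are close as well. They differ by $O(N_j^{-\theta})$ for a Schur multiplier, and by $O(M_j^{-\theta})$ for the diagonal of a bounded operator. When these errors are summable, they obstruct approximation. This is proved in Section \ref{sec-trace}.

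When a series diverges, we construct multipliers that decay at exactly the rate these estimates allow. We first reduce to functions supported in a ball of $X$, which contains infinitely many group elements. In Section \ref{sec-haagerup} we express the $L^p$ norm of such a function through finite matrices, one for each vertex $w$, which record the geodesics passing through $w$. In Section \ref{sec-slow} we define a weighted length that is proper on balls and is additive at $w$ up to small sparse kernels. A smooth cutoff of this length is the required multiplier.

\section{Initial reductions}

\subsection{Notation}

Implicit constants may depend on $p$ and on the constants in (\ref{growth}). Dependence on other parameters is shown by subscripts. No constant depends on the size of matrix coefficients. We write $\EE$ for the average over a finite set.

For a kernel $K$, let $\|K\|_{(p)}$ be its completely bounded norm as a Schur multiplier on $S^p$. We use the following standard facts; see \cite[Section 1]{LS}. The norm is submultiplicative under entrywise products, is the same for $p$ and $p'$, and does not increase when rows or columns are deleted or repeated. For a block diagonal kernel it is the supremum of the norms of the blocks. If $K(x,y)=\langle\alpha(x),\alpha'(y)\rangle$, then $\|K\|_{(\infty)}\leq\sup\|\alpha\|\sup\|\alpha'\|$. In particular, $\|K\|_{(\infty)}$ is at most the largest $\ell^2$ norm of a row, and likewise for columns. Finally, by interpolation,
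\begin{equation}\label{interp}
\|K\|_{(p)}\leq\|K\|_{(\infty)}^{2\theta}\,(\sup|K|)^{1-2\theta}.
\end{equation}
For $a:\Gamma\to\CC$, we write $\|a\|_{(p)}$ for the norm of the kernel $a(g^{-1}h)$.

\subsection{Square complexes}

Let $d$ be the graph metric on the vertices of $X$, and let $[x,y]$ be the set of vertices on geodesics from $x$ to $y$. A \emph{cell} is a vertex, an edge or a square. We recall some standard properties of CAT(0) square complexes \cite{Ch}, \cite{BCGNW}. The distance $d(x,y)$ is the number of hyperplanes separating $x$ from $y$. Any three vertices have a unique \emph{median}, that is, a vertex lying in all three intervals between them. Intervals are convex and embed isometrically in $\ZZ^2$, so $[x,y]$ has $O((n+1)^2)$ vertices within distance $n$ of $x$. At most two edges at a vertex $w$ lead towards $x$, and if there are two, they span a square in $[w,x]$.

We have $w\in[x,y]$ if and only if no edge at $w$ leads towards both $x$ and $y$. By inclusion-exclusion,
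\begin{equation}\label{incl}
\one_{w\in[x,y]}=\sum_{\kappa\ni w}(-1)^{\dim\kappa}\,\one_{\kappa\subset[w,x]}\,\one_{\kappa\subset[w,y]},
\end{equation}
where $\kappa$ runs over cells. For each $x$, at most four cells $\kappa\ni w$ lie in $[w,x]$. Hence the kernel (\ref{incl}) has $\|\cdot\|_{(\infty)}\leq4$.

Fix lifts $o$ of $y_1$ and $o'$ of $y_2$, and write $|g|=d(o,go)$. By a \emph{polynomial} we mean a finite sum $f=\sum_gf(g)\otimes\lambda(g)$ with $f(g)\in\mathbb{M}_r$. It has \emph{radius $n$} if $f(g)=0$ for $|g|>n$, and it is \emph{scalar} if $r=1$. We identify $f$ with the $\Gamma$-invariant operator on $\ell^2(\Gamma o;\CC^r)$ whose kernel is
\begin{equation}\label{kernel}
F(go,ho)=f(g^{-1}h).
\end{equation}
This identification preserves products and adjoints, and the trace of $f$ is $\Tr F(o,o)$.

\subsection{Reduction to a ball}

The first lemma is due to Mizuta \cite{Mi}. We give the proof to make it clear that local finiteness plays no role.

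\begin{lemma}\label{radial}
The kernel $\one_{d(x,y)=n}$ has $\|\cdot\|_{(\infty)}\lesssim(n+1)^2$. Consequently, there are functions $\rho_k\to1$ on $\Gamma$, each supported in a ball $\{|g|\leq n_k\}$, such that $\|T_{\rho_k}\|_{cb}\leq2$ on $L^p(\vn\Gamma)$ for $p\geq2$.
\end{lemma}

\begin{proof}
Let $\alpha_{w,\kappa,i}(x)$ be $1$ if $w\in[x,o]$, $d(w,x)=i$ and $w\in\kappa\subset[w,x]$, and $0$ otherwise. By (\ref{incl}) and the uniqueness of the median of $x,y,o$,
$$
\one_{d(x,y)=n}=\sum_{w,\kappa}\sum_{i=0}^n(-1)^{\dim\kappa}\alpha_{w,\kappa,i}(x)\,\alpha_{w,\kappa,n-i}(y).
$$
For each $x$, only $O((n+1)^2)$ of the numbers $\alpha_{w,\kappa,i}(x)$ with $i\leq n$ are nonzero. This proves the first claim.

Since $d$ is the square of a Hilbert space distance, $e^{-d/k}$ is positive definite. By the first claim, $\rho_k(g)=e^{-|g|/k}\one_{|g|\leq n_k}$ has $\|\rho_k\|_{(\infty)}\leq2$ if $n_k$ is large enough. By (\ref{kernel}), $T_{\rho_k}$ has completely bounded norm at most $2$ on $\vn\Gamma$, and we interpolate with $L^2$.
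\end{proof}

To obtain complete contractions, we follow the duality scheme of \cite{JR} and \cite[Section 3]{LS}. The next lemma allows us to do so without a QWEP assumption.

\begin{lemma}\label{tight}
Let $p\geq2$ and $\epsilon>0$, and let $S\subset\Gamma$ be finite. There is a finite set $S'\subset\Gamma$ with the following property. For every polynomial $f$ supported in $S$ with $\|f\|_p\leq1$, there are polynomials $f'$ supported in $S$ and $f''$ supported in $S'$ such that
$$
\|f-f'\|_p\leq\epsilon,\qquad\big\|f'|f'|^{p-2}-f''\big\|_{p'}\leq\epsilon.
$$
\end{lemma}

\begin{proof}
Let $D=\big(\sum_gf(g)^*f(g)+f(g)f(g)^*\big)^{1/2}$. Let $P_i$ be the spectral projection of $D$ on $(2^{i-1},2^i]$, and let $r_i$ be its rank. Since $\|f(g)\|_p\leq1$, we have $\sum_{i\in\ZZ}2^{ip}r_i\lesssim_S1$. The matrix $P_if(g)P_l$ has operator norm at most $2^{\min(i,l)}$, so
$$
\|P_if(g)P_l\|_p^p\leq2^{-p|i-l|}\,2^{pm}r_m,\qquad m=\max(i,l).
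$$
Partition $\ZZ$ into intervals $Q$ of length $L$, with a uniformly random shift. Put $P_Q=\sum_{i\in Q}P_i$, $f_Q=P_QfP_Q$ and $f'=\sum_Qf_Q$. For fixed $k=i-l$, the blocks $P_if(g)P_l$ have orthogonal rows and orthogonal columns, and each is discarded with probability at most $|k|/L$. The expectation of $\|f-f'\|_p$ is therefore
$$
\lesssim_S\sum_{k\in\ZZ}2^{-|k|}(|k|/L)^{1/p}\lesssim L^{-1/p}.
$$
Choose $L=L(S,\epsilon)$, and then a shift, so that $\|f-f'\|_p\leq\epsilon$.

We have $\|f_Q\|_\infty\leq R_Q:=|S|\,2^{\max Q}$ and $\sum_QR_Q^p\Tr P_Q\lesssim_{S,L}1$. Take $q\in\RR[u]$ with $|q(u)-u^{p/2-1}|\leq\eta$ on $[0,1]$, and let
$$
f''=\sum_QR_Q^{p-2}f_Q\,q(R_Q^{-2}f_Q^*f_Q).
$$
The support of $f''$ lies in a finite set depending only on $S$ and $q$. On the block $Q$, the difference $f'|f'|^{p-2}-f''$ has operator norm at most $\eta R_Q^{p-1}$. Its $L^{p'}$ norm is thus at most $\eta(\sum_QR_Q^p\Tr P_Q)^{1/p'}$, which is at most $\epsilon$ for small $\eta$.
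\end{proof}

\begin{lemma}\label{reduction}
Let $p\geq2$. Suppose that $a_l\to1$ pointwise on $\Gamma$, and that the support of each $a_l$ meets every ball in a finite set. Consider the estimates
\begin{equation}\label{ball-est}
\sup_l\|T_{a_l}f\|_p\lesssim_n\|f\|_p\qquad\text{for $f$ of radius $n$,}\quad n=1,2,\dots
\end{equation}

(a) If (\ref{ball-est}) holds for scalar polynomials, then $L^p(\vn\Gamma)$ and $L^{p'}(\vn\Gamma)$ have the MAP.

(b) If (\ref{ball-est}) holds for all polynomials, then both spaces have the CCAP, implemented by finitely supported Fourier multipliers.
\end{lemma}

\begin{proof}
The functions $a_l\rho_k$ are finitely supported, and
\begin{equation}\label{iterated}
\lim_la_l\rho_k=\rho_k,\qquad\lim_k\rho_k=1.
\end{equation}
In case (a), the multipliers in each of these limits are uniformly bounded, so they converge uniformly on compact sets. This gives the AP. For reflexive spaces, the AP passes to the dual and implies the MAP, by Grothendieck's theorems \cite[Section 1.e]{LT}.

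In case (b), the multipliers in each limit are uniformly completely bounded. We show that $1$ is a pointwise limit of finitely supported $a$ with $\|T_a\|_{cb}\leq1$; the claim for $p'$ follows by taking adjoints. Suppose not. By the Hahn--Banach theorem, there is a finitely supported $\mu$ such that $\mu(a):=\sum_g\mu(g)a(g)$ obeys
$$
|\mu(1)|>1,\qquad|\mu(a)|\leq\|T_a\|_{cb}\quad\text{for all finitely supported }a.
$$
Consider the functions $g\mapsto\Tr(\phi(g)^*f(g))$, where $f,\phi$ are polynomials with $\|f\|_p\leq 1$ and $\|\phi\|_{p'}\leq1$. Taking direct sums shows that they form an absolutely convex set, and this set norms $\|T_a\|_{cb}$. By the bipolar theorem, $\mu$ is the pointwise limit of the functions associated with some sequence $(f_i,\phi_i)$.

Let $\mathcal{Y}_p$ be the ultrapower of $L^p(B(\ell^2)\bar\otimes\vn\Gamma)$ along a free ultrafilter. It is uniformly convex and uniformly smooth, with dual $\mathcal{Y}_{p'}$. Let $\mathcal{Z}_p\subset\mathcal{Y}_p$ be the closure of the classes of bounded sequences of polynomials with a common finite support. The classes $f=(f_i)$ and $\phi=(\phi_i)$ satisfy
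$$
T_af\in\mathcal{Z}_p,\qquad \mu(a)=\langle T_af,\phi\rangle\qquad\text{for finitely supported }a.
$$
The duality map $(z_i)\mapsto(z_i|z_i|^{p-2})$ of $\mathcal{Y}_p$ is continuous, so Lemma \ref{tight} shows that it sends $\mathcal{Z}_p$ into $\mathcal{Z}_{p'}$. The restriction of $\phi$ to $\mathcal{Z}_p$ attains its norm at a unit vector, and by smoothness it is a multiple of the norming functional of that vector. Hence $\phi$ agrees on $\mathcal{Z}_p$ with some $\phi_0\in\mathcal{Z}_{p'}$ of norm at most $1$.

Since $\phi_0\in\mathcal{Z}_{p'}$, the functional $a\mapsto\langle T_af,\phi_0\rangle$ is continuous under pointwise convergence with bounded $\|T_a\|_{cb}$. It equals $\mu(a)$ for finitely supported $a$. Passing to the two limits in (\ref{iterated}), we get $|\mu(1)|=|\langle f,\phi_0\rangle|\leq1$, a contradiction.
\end{proof}

\section{Trace estimates}\label{sec-trace}

For each $v\in V_j$, fix a lift $\tilde v$ and identify its stabilizer with $B_j$. Its neighbours are $\gamma_co$ and $\gamma'_{c'}o'$ for $c,c'\in A_j$. Here the $\gamma_c$ are distinct, the $\gamma'_{c'}$ are distinct, and
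$$
\gamma_{b+c}=b\gamma_c,\qquad\gamma'_{b+c'}=b\gamma'_{c'}\qquad(b\in B_j).
$$
We suppress the dependence on $v$. For a slot $\sigma=(v,c,c')$, define
$$
g(\sigma)=\gamma_c^{-1}\gamma'_{c'} .
$$
This element depends only on the $\Gamma$-orbit of the pair $(\gamma_co,\gamma'_{c'}o')$. Any two lifts of a square of $Y$ differ by an element of $\Gamma$, so $g(\sigma)=g(\sigma')$ for matched slots. Distinct slots with $g(\sigma)=g$ give distinct paths of length two from $o$ to $go'$, and there are at most two such paths. Thus $\sigma\mapsto g(\sigma)$ is at most two-to-one.

Define probability measures $\beta_j^\pm$ on $\Gamma$ by $\beta_j^\pm(a)=\EE_{\sigma\in\Sigma_j^\pm}\,a(g(\sigma))$. By the last remark,
\begin{equation}\label{escape}
\lim_j\beta_j^-(a)=0\qquad\text{for }a\in c_0(\Gamma).
\end{equation}

\begin{lemma}\label{matching}
We have $\|\beta_j^+-\beta_{j+1}^-\|_{\ell^1(\Gamma)}\lesssim(16/31)^j$.
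\end{lemma}

\begin{proof}
Suppose that $\sigma\in\Sigma_j^+$ and $\sigma'\in\Sigma_{j+1}^-$ are both unmatched. By maximality, for $i=1$ or $i=2$, their edges at $y_i$ are within distance $3$ in the link of $y_i$. An edge of $Y$ at a vertex of $V_j$ belongs to the paths of exactly $N_j$ slots. By (\ref{growth}), each of $\sigma,\sigma'$ therefore leaves only $O(N_j^4)$ possibilities for the other. If instead one of the two sets is completely matched, the other has $O(N_j^2)$ unmatched slots by (\ref{sizes}). In either case there are $O(16^j)$ unmatched slots, and the lemma follows from (\ref{sizes}).
\end{proof}

For a finitely supported function $\beta$ on $\Gamma$, let
$$
\mathbf{u}(\beta)=\sum_g\beta(g)\,\lambda(g)\otimes\lambda(g)^*\in L^p(\vn\Gamma)\,\widehat\otimes\,L^{p'}(\vn\Gamma),
$$
where $\widehat\otimes$ is the projective tensor product. Its pairing with an operator $T$ on $L^p(\vn\Gamma)$ is $\beta(a_T)$, where $a_T(g)=\tau(\lambda(g)^*T\lambda(g))$.

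\begin{proposition}\label{step}
For $p\geq2$ and $a:\Gamma\to\CC$, we have
\begin{equation}\label{step-schur}
|\beta_j^-(a)-\beta_j^+(a)|\lesssim N_j^{-\theta}\|a\|_{(p)},
\end{equation}
\begin{equation}\label{step-nuclear}
\|\mathbf{u}(\beta_j^--\beta_j^+)\|\lesssim M_j^{-\theta}.
\end{equation}
\end{proposition}

\begin{proof}
Expanding $\one_{\pi=0}$ in the characters $\zeta$ of $U$ gives
$$
\beta_j^--\beta_j^+=\frac{32}{31}\,\EE_{v\in V_j}\sum_{\zeta\neq1}\beta_{v,\zeta},\qquad
\beta_{v,\zeta}(a)=\EE_{c,c'\in A_j}\,\varepsilon(c+c')\,a(\gamma_c^{-1}\gamma'_{c'}),
$$
where $\varepsilon=\zeta\circ\pi$. It suffices to estimate each $\beta_{v,\zeta}$. If $\chi_0,\chi_1,\chi_2$ are additive characters of a finite field $K$ and $\chi_0\neq1$, then $\sum_{k_1,k_2}\chi_0(k_1k_2)\chi_1(k_1)\chi_2(k_2)$ has modulus $|K|$. Hence, for all characters $\chi$ and all $c\in A_j$,
\begin{equation}\label{flat}
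\Big|\sum_{c'\in A_j}\varepsilon(c')\chi(c')\Big|\leq(32N_j)^{1/2},\qquad
\Big|\sum_{b\in B_j}\varepsilon(c+b)\chi(b)\Big|\leq(32M_j)^{1/2}.
\end{equation}

By the first bound, the matrix $(\varepsilon(c+c'))_{c,c'}$ has $S^p$ norm $O(N_j^{1/2+1/p})$. The all-ones matrix has $S^{p'}$ norm $N_j$. Applying the Schur multiplier to the former and pairing with the latter, we get
$$
|\beta_{v,\zeta}(a)|\lesssim N_j^{-2}N_j^{1/2+1/p}N_j\|a\|_{(p)}=N_j^{-\theta}\|a\|_{(p)}.
$$

For (\ref{step-nuclear}), replace $c'$ by $b+c'$ and average over $b\in B_j$. Write $g_b=\gamma_c^{-1}b\gamma'_{c'}$. By orthogonality of characters, $\mathbf{u}(\beta_{v,\zeta})$ is the average over $c,c'\in A_j$ and $\chi\in\widehat{B_j}$ of
$$
M_j^{-1}\Big(\sum_{b\in B_j}\varepsilon(c+c'+b)\chi(b)\lambda(g_b)\Big)\otimes\Big(\sum_{b\in B_j}\chi(b)\lambda(g_b)\Big)^*.
$$
Multiplication by unitaries preserves $L^p$ norms, so the norms of both sums can be computed in $\vn B_j=L^\infty(\widehat{B_j})$. The first sum has $L^p$ norm $O(M_j^{1/2})$ by (\ref{flat}). The second has $L^{p'}$ norm $M_j^{1/p}$. This proves (\ref{step-nuclear}).
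\end{proof}

\section{A Haagerup inequality in $L^p$}\label{sec-haagerup}

In this section we use only that $X$ is a CAT(0) square complex, that the vertex stabilizers $\Gamma_w$ are finite, and that $\Gamma_o$ is trivial. Let $\calw$ be a set of representatives for the orbits of vertices. For a polynomial $f$ with kernel $F$, define
$$
F^w(x,y)=F(x,y)\one_{w\in[x,y]},\qquad
[f]_p=\Big(\sum_{w\in\calw}|\Gamma_w|^{-1}\|F^w\|_{S^p}^p\Big)^{1/p}.
$$
Each $F^w$ has finitely many nonzero entries, and $F^w=0$ for all but finitely many $w\in\calw$.

\begin{proposition}\label{haagerup}
For $2\leq p<\infty$ and every polynomial $f$ of radius $n$, we have $\|f\|_p\sim_n[f]_p$.
\end{proposition}

\begin{proof}
Consider the linear map $f\mapsto(\one_{d\leq n}F^w)_{w\in\calw}$ on $\mathbb{M}_r\otimes\vn\Gamma$, and equip its target with the trace $\sum_w|\Gamma_w|^{-1}\Tr$. The map is bounded on $L^\infty$ by (\ref{incl}) and Lemma \ref{radial}. It is bounded on $L^2$ because
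$$
\sum_{w\in\calw}|\Gamma_w|^{-1}\|\one_{d\leq n}F^w\|_2^2=\sum_{|g|\leq n}\big|[o,go]\big|\,\|f(g)\|_2^2.
$$
Interpolation gives $[f]_p\lesssim_n\|f\|_p$.

For the converse, put
$$
Z_{w,k}(x,y)=F^w(x,y)\one_{d(w,y)=k},\qquad H_k=\sum_wZ_{w,k}^*Z_{w,k},
$$
where $w$ runs over all vertices. Each $H_k$ is the kernel of a positive polynomial, and $H_k=0$ for $k<0$. Since $(F\xi)(x)=\sum_{k=0}^n(Z_{x,k}\xi)(x)$, we have $F^*F\leq(n+1)\sum_{k=0}^nH_k$. By induction on $k$, it suffices to prove that
\begin{equation}\label{induct}
\|H_k\|_{p/2}^{p/2}\lesssim_n\|H_{k-1}+H_{k-2}\|_{p/2}^{p/2}+[f]_p^p,\qquad0\leq k\leq n.
\end{equation}

Fix $k$ and $t>0$. Let $\Pi_w=\one_{[0,t^2]}(Z_{w,k}Z_{w,k}^*)$, and split $H_k$ into the invariant operators
$$
H'=\sum_wZ_{w,k}^*\Pi_wZ_{w,k},\qquad H''=\sum_wZ_{w,k}^*(1-\Pi_w)Z_{w,k}.
$$
Let $r_w(t)$ be the number of singular values of $Z_{w,k}$ that exceed $t$. The range of $Z_{w,k}^*(1-\Pi_w)$ is a $\Gamma_w$-invariant space of finitely supported vectors, of dimension $r_w(t)$. The representation of $\Gamma$ induced from it has von Neumann dimension $r_w(t)/|\Gamma_w|$. Summation maps this representation boundedly and equivariantly, with dense range, to the closed span of the translates of that space. Hence the support projection of $H''$ has trace at most
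$$
R(t)=\sum_{w\in\calw}|\Gamma_w|^{-1}r_w(t).
$$

We claim that
\begin{equation}\label{small}
H'\leq C_n\,(t^2+H_{k-1}+H_{k-2}).
\end{equation}
Let $\xi$ be a finitely supported vector, and let $\xi_w$ be its restriction to those $y$ for which $w\in[o,y]$ and $d(w,y)=k$. Then $\sum_w\|\xi_w\|^2\lesssim_n\|\xi\|^2$. For a cell $\kappa\ni w$, let $w_\kappa$ be the vertex of $\kappa$ opposite to $w$. We have
$$
Z_{w,k}(x,y)\one_{\kappa\subset[w,y]}=\one_{w\in[x,w_\kappa]}\,Z_{w_\kappa,k-\dim\kappa}(x,y).
$$
Indeed, both sides restrict $F$ to the pairs for which $x,w,w_\kappa,y$ lie on a geodesic in this order and $d(w,y)=k$. Applying (\ref{incl}) to the pair $(o,y)$, we get
$$
Z_{w,k}\xi=Z_{w,k}\xi_w-\sum_{\substack{w\in\kappa\subset[w,o]\\ \dim\kappa\geq1}}(-1)^{\dim\kappa}\,\one_{w\in[\,\cdot\,,w_\kappa]}\,Z_{w_\kappa,k-\dim\kappa}\,\xi .
$$
The sum has at most three terms. Apply $\Pi_w$, and use $\|\Pi_wZ_{w,k}\|\leq t$ for the first term and $\|\Pi_w\|\leq1$ for the others. Summing over $w$ gives
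$$
\langle H'\xi,\xi\rangle\leq4t^2\sum_w\|\xi_w\|^2+4\sum_{i=1}^2\sum_{w'}\ \sum_{w:\,d(w,w')=i}\big\|\one_{w\in[\,\cdot\,,w']}\,Z_{w',k-i}\,\xi\big\|^2 .
$$
For fixed $x$ and $w'$, only $O(1)$ vertices $w\in[x,w']$ have $d(w,w')\leq2$. This proves (\ref{small}).

Let $\nu(H,s)$ denote the trace of $\one_{(s,\infty)}(H)$. By (\ref{small}), the range of $\one_{(2C_nt^2,\infty)}(H_k)$ contains no nonzero vector that lies both in $\ker H''$ and in the range of $\one_{[0,t^2]}(H_{k-1}+H_{k-2})$. Therefore
$$
\nu(H_k,2C_nt^2)\leq\nu(H_{k-1}+H_{k-2},t^2)+R(t).
$$
We integrate against $pt^{p-1}dt$. Since $\int_0^\infty r_w(t)pt^{p-1}dt=\|Z_{w,k}\|_p^p\leq\|F^w\|_p^p$, we obtain (\ref{induct}).
\end{proof}

\section{Slowly varying multipliers}\label{sec-slow}

\subsection{Rectangles}

Call a vertex of $X$ \emph{singular} of level $j$ if it lies over $V_j$, and \emph{regular} if it lies over $y_1$ or $y_2$. Every edge has exactly one singular endpoint, whose level we call the level of the edge. The construction gives the following facts.

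\begin{itemize}
\item Opposite edges of a square have consecutive levels, and only two levels occur in each square.
\item An edge of level $j$ lies in at most $N_j$ squares.
\item Each vertex meets finitely many edges of each level.
\item The link of a regular vertex has no $4$-cycle.
\end{itemize}

Fix a vertex $w$, and let $\mathcal{H}(x)$ be the set of hyperplanes separating $x$ from $w$. We call a pair of vertices $(u,v)$ \emph{spanning} if $\mathcal{H}(u)$ and $\mathcal{H}(v)$ are disjoint and nonempty, and their union is $\mathcal{H}(z)$ for some vertex $z$. We then write $z=u\vee v$.

The hyperplanes in $\mathcal{H}$ of a median are those that belong to at least two of the three sets involved. Taking medians therefore identifies $[w,u\vee v]$ with $[w,u]\times[w,v]$. Since $X$ is two-dimensional, both factors are paths, and $[w,u\vee v]$ is a rectangular grid. We say that $(u,v)$ has \emph{type} $(j,j')$ if the first edges of the two paths have levels $j$ and $j'$. Necessarily $|j-j'|\leq1$.

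\begin{lemma}\label{sparse}
For each $v$, there are $O(N_j)$ spanning pairs $(u,v)$ of type $(j,j')$ with $d(w,u)\leq d(w,v)$.
\end{lemma}

\begin{proof}
An interior vertex of a grid has a $4$-cycle in its link, so it is singular. No two singular vertices are adjacent. Hence either $d(w,u)=1$, or $d(w,u)=d(w,v)=2$. In the first case, $u$ is determined by a square containing the first edge of $[w,v]$, so there are $O(N_j)$ choices.

In the second case, the centre $z_0$ of the grid is singular, so the midpoint $v_1$ of $[w,v]$ is regular. The two squares of the grid at $v_1$ form a path of length two in the link of $v_1$, joining the edges $v_1w$ and $v_1v$. Such a path is unique. Thus $v$ determines $z_0$ and the midpoint $u_1$ of $[w,u]$. Finally, $u$ is determined by a square containing the edge $u_1z_0$, which again leaves $O(N_j)$ choices.
\end{proof}

\subsection{A weighted length}

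Let $0<\delta_j\leq1$, with $\delta_{j+1}\sim\delta_j$ and $\sum_j\delta_j=\infty$. Give an edge $e$ of level $j$ the weight $h(e)=\sum_{i<j}\delta_i$, and define the symmetric $\Gamma$-invariant kernel
$$
\psi(x,y)=\sum_{e\subset[x,y]}h(e)-\frac12\sum_{Q\subset[x,y]}\ \sum_{e\subset Q}h(e),
$$
where $e$ runs over edges and $Q$ over squares.

\begin{lemma}\label{length}
(a) For all $n$ and $R$, the set $\{g:\ |g|\leq n,\ \psi(o,go)\leq R\}$ is finite.

(b) For each vertex $w$ there is a real kernel $\omega_w$, supported on spanning pairs, such that
\begin{equation}\label{additive}
\psi(x,y)=\psi(x,w)+\psi(w,y)+\sum_{u\in[w,x]}\ \sum_{v\in[w,y]}\omega_w(u,v)\qquad\text{if }w\in[x,y].
\end{equation}
If $(u,v)$ has type $(j,j')$ and $d(w,u),d(w,v)\leq n$, then $|\omega_w(u,v)|\lesssim_n\delta_j$.
\end{lemma}

\begin{proof}
Assign each cell to its vertex farthest from $w$. The cells assigned to $z$ lie in $[w,z]$. If $w\in[x,y]$, the convexity of $[x,y]$ gives
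\begin{equation}\label{vertexsum}
\psi(x,y)=\sum_{z\in[x,y]}c_w(z),
\end{equation}
where $c_w$ is as follows. We have $c_w(w)=0$. If exactly one edge $e$ at $z$ leads towards $w$, then $c_w(z)=h(e)$. If two edges $e_1,e_2$ do so, and $e_1',e_2'$ are the opposite edges in the square they span, then
\begin{equation}\label{corner}
c_w(z)=\tfrac12\big(h(e_1)-h(e_1')+h(e_2)-h(e_2')\big).
\end{equation}
If the square has levels $i$ and $i+1$, this is at most $\delta_i$ in absolute value.

For (a), take $w=x=o$ and $y=go$. The terms (\ref{corner}) contribute $O_n(1)$ to (\ref{vertexsum}), and the other terms are nonnegative. Since $\sum_j\delta_j=\infty$, the edges appearing in those other terms have levels bounded in terms of $n$ and $R$. Any other edge of $[o,go]$ is opposite, in a square, to an edge closer to $o$. After at most $n$ such moves, each changing the level by one, we reach an edge of the first kind. Thus all edges of $[o,go]$ have bounded level, which leaves finitely many $g$.

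For (b), note that $\mathcal{H}(x)$ and $\mathcal{H}(y)$ are disjoint, and that $z\in[x,y]$ if and only if $\mathcal{H}(z)\subset\mathcal{H}(x)\cup\mathcal{H}(y)$. Hence $(u,v)\mapsto u\vee v$ is a bijection from the spanning pairs in $[w,x]\times[w,y]$ onto $[x,y]\setminus([w,x]\cup[w,y])$. Its inverse sends $z$ to the medians of $w,z,x$ and of $w,z,y$. Now (\ref{additive}) follows from (\ref{vertexsum}), with $\omega_w(u,v)=c_w(u\vee v)$. This value is given by (\ref{corner}) for the far corner square of the grid, whose levels are $j+O(n)$.
\end{proof}

\subsection{The multiplier estimates}

Fix $\Phi\in C_c^\infty(\RR)$ with $\Phi(0)=1$, and write $\Phi(u)=\int e^{isu}\varphi(s)\,ds$ with $\varphi$ a Schwartz function. Define
$$
a_l(g)=\Phi\big(\psi(o,go)/l\big),\qquad l\geq1.
$$
Then $a_l\to1$ pointwise, and by Lemma \ref{length}(a) the support of $a_l$ meets every ball in a finite set.

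\begin{proposition}\label{multiplier}
Let $p\geq2$.

(a) If $\sum_jN_j^{-\theta}=\infty$ and $\delta_j=N_j^{-\theta}$, then (\ref{ball-est}) holds for all polynomials.

(b) If $\sum_jM_j^{-\theta}=\infty$ and $\delta_j=M_j^{-\theta}$, then (\ref{ball-est}) holds for scalar polynomials.
\end{proposition}

\begin{proof}
Let $f$ have radius $n$. By Proposition \ref{haagerup}, it suffices to bound $[T_{a_l}f]_p$. Passing from $f$ to $T_{a_l}f$ multiplies the entries of $F^w$ by $\Phi(\psi(x,y)/l)$. On the support of $F^w$, the identity (\ref{additive}) holds and $x,y$ are within distance $n$ of $w$. We restrict all kernels below to vertices within that distance.

(a) For $s\in\RR$, let $K_{j,j'}$ be the part of the kernel $e^{is\omega_w}-1$ supported on pairs of type $(j,j')$. Its entries are $O_n(|s|\delta_j)$. By Lemma \ref{sparse} and symmetry, it is the sum of a kernel with $O(N_j)$ nonzero entries in each column and a kernel with $O(N_j)$ nonzero entries in each row. Hence $\|K_{j,j'}\|_{(\infty)}\lesssim_n|s|\delta_jN_j^{1/2}$, and (\ref{interp}) gives
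$$
\|K_{j,j'}\|_{(p)}\lesssim_n|s|\,\delta_jN_j^{\theta}=|s|.
$$
For each of the three values of $j'-j$, these kernels occupy disjoint rows and disjoint columns. Therefore
\begin{equation}\label{phase}
\|e^{is\omega_w}\|_{(p)}\lesssim_n1+|s|,
\end{equation}
uniformly in $w$.

List the vertices of $[w,x]$ as $u_1(x),\dots,u_m(x)$, where $m=O_n(1)$ is independent of $x$ and the list is padded with copies of $w$. By (\ref{additive}), on the support of $F^w$ we have
$$
e^{is\psi(x,y)}=e^{is\psi(x,w)}e^{is\psi(w,y)}\prod_{k,k'=1}^me^{is\omega_w(u_k(x),u_{k'}(y))}.
$$
Each factor in the double product is obtained from the kernel in (\ref{phase}) by deleting and repeating rows and columns. It follows that
$$
\big\|\Phi(\psi/l)F^w\big\|_p\lesssim_n\|F^w\|_p\int(1+|s|/l)^{m^2}|\varphi(s)|\,ds\lesssim_n\|F^w\|_p,
$$
where the product on the left is entrywise. Thus $[T_{a_l}f]_p\lesssim_n[f]_p\lesssim_n\|f\|_p$.

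(b) If $w$ is singular of level $j$, all spanning pairs have type $(j,j)$, and $\delta_j=|\Gamma_w|^{-\theta}$. If $w$ is regular, then $|\Gamma_w|=1$. In both cases $|\omega_w|\lesssim_n|\Gamma_w|^{-\theta}$. On the support of $F^w$, we therefore have
$$
\Phi\Big(\frac{\psi(x,y)}{l}\Big)=\Phi\Big(\frac{\psi(x,w)+\psi(w,y)}{l}\Big)+E_w(x,y),\qquad|E_w|\lesssim_n|\Gamma_w|^{-\theta}.
$$
The first kernel on the right has $\|\cdot\|_{(p)}\leq\|\varphi\|_1$. For the second, we use $\|\cdot\|_{S^p}\leq\|\cdot\|_{S^2}$ and $\theta+1/p=1/2$ to get
$$
|\Gamma_w|^{-1/p}\|E_wF^w\|_p\lesssim_n|\Gamma_w|^{-1/2}\|F^w\|_2,
$$
again with an entrywise product. Summing over $\calw$ gives
$$
[T_{a_l}f]_p\lesssim_n[f]_p+[f]_2\lesssim_n\|f\|_p+\|f\|_2.
$$
For scalar $f$ we have $\|f\|_2\leq\|f\|_p$, and the proof is complete.
\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-series}}

\subsection{Proof of Theorem \ref{thm-series}}

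The positive assertions for $\Gamma$ follow from Proposition \ref{multiplier} and Lemma \ref{reduction}. They pass to every subgroup $G$, since the conditional expectation $T_{\one_G}$ is a completely contractive projection onto $L^p(\vn G)$.

We now choose the subgroup. If $\sum_jN_j^{-\theta(p)}=\infty$ for all $p$, then the same holds for $M_j\leq N_j$, and there is nothing more to prove. Otherwise, fix $q>2$ for which this series converges. The kernel $\one_G(g^{-1}h)$ is block diagonal with constant blocks, so $\|\one_G\|_{(q)}=1$ for every subgroup $G$. By Lemma \ref{matching} and (\ref{step-schur}), there is a $j_0$ such that
$$
|\beta_j^-(\one_G)-\beta_{j_0}^-(\one_G)|\leq1/2\qquad\text{for all }j\geq j_0\text{ and all }G.
$$
Let $G$ be generated by the finite set $\{g(\sigma):\sigma\in\Sigma_{j_0}^-\}$, or let $G=\Gamma$. In either case,
\begin{equation}\label{half}
\beta_j^-(\one_G)\geq1/2,\qquad j\geq j_0.
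\end{equation}
By duality, it suffices to prove the negative assertions for $p>2$.

Suppose that $\sum_jN_j^{-\theta}<\infty$. By Lemma \ref{matching}, (\ref{step-schur}) and (\ref{escape}), every finitely supported $a$ satisfies
$$
|\beta_j^-(a)|\lesssim\|a\|_{(p)}\sum_{i\geq j}\big(N_i^{-\theta}+(16/31)^i\big).
$$
Assume that $G$ has $\Schur$. Extend the approximating functions by zero to $\Gamma$, which does not change their norms. They converge pointwise to $\one_G$, and $\beta_j^-$ is finitely supported. Passing to the limit in the last inequality, we find that $\beta_j^-(\one_G)\to0$. This contradicts (\ref{half}).

Suppose now that $\sum_jM_j^{-\theta}<\infty$. By Lemma \ref{matching} and (\ref{step-nuclear}), the tensors $\mathbf{u}(\beta_j^-)$ converge in the projective norm to some $\mathbf{u}$. The Fourier coefficients of an element of $L^1(\vn\Gamma)$ vanish at infinity, so $a_T\in c_0(\Gamma)$ whenever $T$ has finite rank. By (\ref{escape}), $\langle\mathbf{u},T\rangle=0$ for all such $T$. The pairing with $\mathbf{u}$ is continuous for uniform convergence on compact sets \cite[Section 1.e]{LT}. If $L^p(\vn G)$ had the AP, then $T_{\one_G}$ would be a limit of finite rank maps in that topology, so that $\langle\mathbf{u},T_{\one_G}\rangle=0$. But this pairing equals $\lim_j\beta_j^-(\one_G)$, which again contradicts (\ref{half}).

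\subsection{Proof of Theorem \ref{thm-main}}

Every symmetric interval $I$ has one of the three forms below. Set
$$
n_j(I)=\begin{cases}
2^j&\text{if }I=\{2\},\\
j^{1/\theta_0}&\text{if }I=\{p:\theta(p)\leq\theta_0\},\ \ 0<\theta_0<1/2,\\
\big(j\log^2(j+1)\big)^{1/\theta_0}&\text{if }I=\{p:\theta(p)<\theta_0\},\ \ 0<\theta_0\leq1/2.
\end{cases}
$$
Then $\sum_jn_j(I)^{-\theta(p)}$ diverges exactly when $p\in I$. For $I\subset J$ we have $1\lesssim n_j(J)\lesssim n_j(I)$, with constants depending on the intervals. We can therefore choose the fields in Section \ref{construct} so that
$$
|K_j|^2\sim n_j(J),\qquad|K_j'|^2\sim n_j(I)/n_j(J).
$$
This gives $M_j\sim n_j(J)$ and $N_j\sim n_j(I)$, so (\ref{growth}) holds. The finitely generated group provided by Theorem \ref{thm-series} has all the required properties.

\end{document}
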